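\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbf P}}
\def\OO{{\mathcal O}}
\def\R{\mathbf{R}}
\def\SS{\mathcal{S}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\N{\mathcal{N}}
\def\Supp{\operatorname{Supp}}
\def\codim{\operatorname{codim}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[An index theorem for coherent sheaves]{An index theorem for coherent sheaves on abelian varieties, with applications to regularity}
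\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\setlength{\parskip}{.1 in}

\section{Introduction}

The regularity conditions of Pareschi and Popa (\cite{pp1}, \cite{pp3}) for a coherent sheaf $\F$ on a polarized abelian variety $(A,L)$ are governed by the \emph{cohomological rank functions} $h^i_\F(t)$ of Barja--Pardini--Stoppino \cite{bps} and Jiang--Pareschi \cite{jp}. These measure the generic cohomology of $\F$ twisted by $tL$. For a line bundle they are given by Mumford's Index Theorem (\cite{mumford} \S16). The Hilbert polynomial has $g=\dim A$ real roots $s_1\ge\dots\ge s_g$, and for $s_i>t>s_{i+1}$ only $h^i$ is nonzero. On surfaces there is a description for all sheaves in terms of Bridgeland stability, due to Lahoz and Rojas \cite{lr}. In higher dimension one knows continuity and the germs at rational points \cite{jp}, and convexity results for $h^0$ \cite{bps}, but no global description seems to be available.

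This paper gives such a description. Its main result, Theorem \ref{index}, says that the Index Theorem holds for \emph{every} coherent sheaf, in every dimension, if superpositions are allowed:
$$h^i_\F(t)=\int_{s_i>t>s_{i+1}}\ \prod_{j=1}^g\frac{|t-s_j|}{1+|s_j|}\ d\mu(s)\qquad\hbox{for all $i$ and $t$.}$$
Here $\mu$ is a positive measure carried by a totally ordered family of sequences $s$. Conversely, every such integral is a limit of multiples of rank functions of vector bundles (Theorem \ref{cone}). Thus we determine the closed cone spanned by all cohomological rank functions, and it depends only on $g$.

After the preliminaries in \S2, both statements are proved in \S3. The essential input is the Boij--S\"oderberg theory of Eisenbud and Schreyer on projective space (\cite{es1}, \cite{es2}). We carry it over to $A$ by rescaling with multiplication maps, a device that goes back to Pardini \cite{pardini}. An asymptotic transfer of Boij--S\"oderberg cones to other varieties was obtained earlier in positive characteristic, using Frobenius, by Iyengar, Ma and Walker \cite{imw}.

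In \S4 the comparison with projective space settles a question from \cite{pp3} \S3. It is proved there that the tensor product of two $M$-regular sheaves is $M$-regular if one of them is locally free. We show that this hypothesis cannot be removed, on any abelian variety of dimension at least $5$.

In \S5 we apply the main theorem to subschemes without intermediate cohomology, which we call ACM. We obtain sharp bounds for their degree. On an indecomposable principally polarized abelian variety, the ACM subschemes of minimal degree turn out to be exactly the $GV$-subschemes of \cite{pp2}. This proves, for ACM subschemes, the conjecture of \emph{loc. cit.} that minimal class implies generic vanishing. We do not prove that conjecture in general, nor Debarre's conjecture on minimal classes \cite{debarre}.

Finally, in \S6 we compute all the rank functions of the ideal of any Brill--Noether locus $W^r_d$ of the expected dimension (Theorem \ref{bn}). These loci are ACM, and their measure comes from a Selberg density. This answers the question in \cite{pp3} \S7.2 on the least $k$ for which $\I_{W^r_d}(k\Theta)$ is $M$-regular: for such loci, with $r\ge1$ and $d\le g-1$, it is $k=r+1$ (Theorem \ref{bn-reg}). The cases of $W_d$ and $W^1_{g-1}$ are in \cite{pp1} and \cite{pp3}. For Petri general curves, Lombardi and Niu \cite{ln} gave upper bounds, for instance one of the order of $4\sqrt{\codim W^r_d}$.

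\section{Cohomological rank functions and supernatural tables}

We work over $\CC$. Let $A$ be an abelian variety of dimension $g\ge1$, with dual $\widehat A$, and let $L$ be a symmetric ample line bundle on $A$. Multiplication by $n$ is denoted $n_A$. We write $\R\widehat\SS$ for the Fourier--Mukai functor from $A$ to $\widehat A$, $\R\SS$ for the one in the opposite direction, and $\R\Delta\F=\R\mathcal{H}om(\F,\OO_A)$.

\noindent
{\bf Regularity and rank functions.}
Put $V^i(\F)=\{\alpha\in\widehat A\mid H^i(\F\otimes\alpha)\ne0\}$. A coherent sheaf $\F$ is \emph{$GV$} if $\codim V^i(\F)\ge i$ for all $i>0$. It is \emph{$M$-regular} if all these inequalities are strict, and it satisfies $IT_0$ if all these loci are empty.

\begin{proposition}[\cite{pp3}, Proposition 3.1]\label{twist}
If $\F$ is $GV$ and $H$ is locally free and satisfies $IT_0$, then $\F\otimes H$ satisfies $IT_0$.
\end{proposition}

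For integers $k$ and $n\ge1$, and $\alpha\in\widehat A$, consider the vector bundle
$$V_{k,n}(\alpha)={n_A}_*(L^k\otimes\alpha).$$
The cohomological rank functions of $\F$ are defined at $t=k/n^2$ by
$$h^i_\F(t)=n^{-2g}\,h^i(\F\otimes V_{k,n}(\alpha)),\qquad\alpha\hbox{ general}.$$
The value depends only on $t$. The alternating sum of these functions is the polynomial $\chi_\F(t)=\int_A\ch(\F)\,e^{tc_1(L)}$. We call $h_\F=(h^0_\F,\dots,h^g_\F)$ the \emph{rank table} of $\F$.

\begin{theorem}[\cite{jp}, \S\S2--3]\label{jp}
The functions $h^i_\F$ extend continuously to $\RR$. For small $t>0$, the function $\chi(L)\,t^{-g}h^i_\F(t)$ is the value at $1/t$ of the Hilbert polynomial of $\phi_L^*R^{g-i}\widehat\SS(\R\Delta\F)$. Likewise $\chi(L)\,t^{-g}h^i_\F(-t)$ is the value at $1/t$ of the Hilbert polynomial of $\phi_L^*R^i\widehat\SS\F$. Here $\phi_L:A\to\widehat A$ is the isogeny given by $L$.
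\end{theorem}

A sheaf $\F$ is $GV$ if and only if $R^j\widehat\SS(\R\Delta\F)=0$ for $j\ne g$ (\cite{pp3}, Theorem 2.3). The last two results therefore give:

\begin{corollary}\label{criterion}
$\F$ is $GV$ if and only if $h^i_\F(t)=0$ for all $i>0$ and $t>0$. It satisfies $IT_0$ if and only if the same vanishing holds for $t>-\epsilon$, for some $\epsilon>0$.
\end{corollary}

\begin{lemma}\label{rescale}
Let $t=k/n^2$ and $m=nj$, with $j$ a positive integer.

\noindent (a) As $j\to\infty$, $m^{-2g}\,h^i(m_A^*\F\otimes L^{m^2t})$ tends to $h^i_\F(t)$.

\noindent (b) $h^i_{{m_A}_*\F}(t)=h^i(\F\otimes L^{m^2t}\otimes\beta)$ for general $\beta\in\widehat A$.
\end{lemma}

\begin{proof}
(a) Put $\G=n_A^*\F\otimes L^k$. Then $m_A^*\F\otimes L^{m^2t}=j_A^*\G$, and
$$h^i(j_A^*\G)=\sum_{\alpha\in\widehat A[j]}h^i(\G\otimes\alpha).$$
The summands are bounded, and they take their generic value outside a proper Zariski closed set. By equidistribution that set contains $o(j^{2g})$ points of $\widehat A[j]$.

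\noindent (b) The bundle $m_A^*V_{k,n}(\alpha)$ is the direct sum of the $n^{2g}$ line bundles $j_A^*t_x^*(L^k\otimes\alpha)$, with $x\in A[n]$. Each has the form $L^{m^2t}\otimes\beta$, where $\beta$ is general if $\alpha$ is. Now use the projection formula.
\end{proof}

\noindent
{\bf Supernatural tables.}
Let $\Sigma$ be the compact space of sequences $s=(s_1\ge\dots\ge s_g)$ with entries in $[-\infty,\infty]$. We order it termwise, and call a totally ordered subset a \emph{chain}. For $t\in\RR$ let $i(s,t)=\#\{j\mid s_j>t\}$, and set
$$\gamma^i_s(t)=\prod_{j=1}^g\frac{|t-s_j|}{1+|s_j|}\quad\hbox{if }i=i(s,t),\qquad\gamma^i_s(t)=0\quad\hbox{otherwise.}$$
A factor with $s_j=\pm\infty$ is read as $1$. The product vanishes wherever $i(s,t)$ jumps, so $\gamma^i$ is continuous on $\Sigma\times\RR$. A \emph{measure} will always be a positive Borel measure, and the \emph{table} $\gamma_\mu$ of a measure $\mu$ on $\Sigma$ is given by $\gamma^i_\mu(t)=\int\gamma^i_s(t)\,d\mu(s)$.

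\begin{theorem}[Eisenbud--Schreyer]\label{es}
Call $z\in\Sigma$ a root sequence if it consists of strictly decreasing integers $z_1>\dots>z_p$, with $0\le p\le g$, followed by entries $-\infty$.

\noindent (1) \emph{(\cite{es2})} For every coherent sheaf $\G$ on $\PP^g$ there are a chain $Z$ of root sequences, possibly infinite, and real numbers $q_z>0$, such that
$$h^i(\G(k))=\sum_{z\in Z}q_z\,\gamma^i_z(k)\qquad\hbox{for all $i$ and all }k\in\ZZ.$$

\noindent (2) \emph{(\cite{es1})} For all integers $z_1>\dots>z_g$ there is a nonzero vector bundle $\E$ on $\PP^g$ such that, for every $k\in\ZZ$,
$$H^i(\E(k))=0\ \hbox{ for }i\ne i(z,k),\qquad\chi(\E(k))=\frac{\rk\E}{g!}\prod_j(k-z_j).$$
\end{theorem}

\begin{lemma}\label{compact}
(a) If $s\in\Supp\mu$ and $t$ is not an entry of $s$, then $\gamma_\mu^{i(s,t)}(t)>0$.

\noindent (b) Given distinct $t_0,\dots,t_g\in\RR$, there is a constant $c$ such that $\mu(\Sigma)\le c\sum_{i,j}\gamma^i_\mu(t_j)$ for all $\mu$.

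\noindent (c) Let $\mu_k$ be finite measures whose tables converge at each point of a dense subset of $\RR$. Then a subsequence converges weakly to a finite measure $\mu$, and along it $\gamma_{\mu_k}\to\gamma_\mu$ locally uniformly. If each $\mu_k$ is supported on a chain, so is $\mu$.
\end{lemma}

\begin{proof}
Part (a) follows from continuity. For (b), no $s$ has all of $t_0,\dots,t_g$ among its entries. Hence the continuous function $\sum_{i,j}\gamma^i_s(t_j)$ has a positive minimum on $\Sigma$.

In (c) the masses are bounded by (b), so a subsequence converges weakly. The tables then converge locally uniformly, since $\gamma^i$ is uniformly continuous on compact subsets of $\Sigma\times\RR$. Suppose that $s,s'\in\Supp\mu$ are incomparable. They have neighborhoods $U,U'$ such that no point of $U$ is comparable to a point of $U'$. For large $k$ in the subsequence both $\mu_k(U)$ and $\mu_k(U')$ are positive, so $\mu_k$ is not supported on a chain.
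\end{proof}

\section{The Index Theorem for coherent sheaves}

\begin{theorem}\label{index}
For every coherent sheaf $\F$ on $A$ there is a finite measure $\mu$ on $\Sigma$, supported on a chain, such that
$$h^i_\F(t)=\int_\Sigma\gamma^i_s(t)\,d\mu(s)\qquad\hbox{for all $i$ and all }t\in\RR.$$
If $\dim\Supp\F=d<g$, then $s_{d+1}=-\infty$ on $\Supp\mu$.
\end{theorem}

\begin{proof}
Replacing $L$ by $L^c$ replaces $h_\F(t)$ by $h_\F(ct)$. On the other hand $\gamma_s(t/c)$ is the product of $\gamma_{cs}(t)$ with a positive continuous function of $s\in\Sigma$. So we may assume that $L$ is very ample. Choose a finite morphism $\pi:A\to\PP^g$ with $\pi^*\OO(1)=L$.

Apply Theorem \ref{es}(1) to the sheaf $\pi_*m_A^*\F$, obtaining a chain $Z_m$ and coefficients $q_z$. For $z\in Z_m$ we have
$$\gamma_z(m^2t)=w_z\,\gamma_{z/m^2}(t),\qquad\hbox{where }\ w_z=\prod_{z_j\ne-\infty}\frac{m^2+|z_j|}{1+|z_j|}.$$
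The measure $\mu_m=m^{-2g}\sum_{z\in Z_m}q_zw_z\,\delta_{z/m^2}$ therefore satisfies
\begin{equation}\label{scaled}
\gamma^i_{\mu_m}(t)=m^{-2g}\,h^i(m_A^*\F\otimes L^{m^2t})\qquad\hbox{whenever }m^2t\in\ZZ.
\end{equation}
It is finite by Lemma \ref{compact}(b). Its support is the closure of a chain, hence a chain.

Let $m$ run through the factorials. By (\ref{scaled}) and Lemma \ref{rescale}(a), $\gamma_{\mu_m}(t)$ tends to $h_\F(t)$ for every rational $t$. Lemma \ref{compact}(c) gives a finite measure $\mu$, supported on a chain, with $\gamma_\mu=h_\F$ on $\QQ$. Both sides are continuous, so they agree on $\RR$. The last assertion follows from Lemma \ref{compact}(a), since $h^i_\F\equiv0$ for $i>d$.
\end{proof}

Up to scaling and passing to limits, rank tables obey no other constraint.

\begin{theorem}\label{cone}
For a tuple $h=(h^0,\dots,h^g)$ of functions on $\RR$, the following are equivalent:

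\noindent (1) $h$ is a locally uniform limit of positive multiples of rank tables of coherent sheaves on $A$.

\noindent (2) The same holds with vector bundles in place of coherent sheaves.

\noindent (3) $h=\gamma_\mu$ for a finite measure $\mu$ on $\Sigma$.

\noindent (4) $h=\gamma_\mu$ for a finite measure $\mu$ supported on a chain.

\noindent In particular the closed cone spanned by the rank tables is the same for all polarized abelian varieties of dimension $g$.
\end{theorem}

\begin{proof}
The implications $(2)\Rightarrow(1)$ and $(4)\Rightarrow(3)$ are trivial, and $(1)\Rightarrow(4)$ follows from Theorem \ref{index} and Lemma \ref{compact}(c). We prove $(3)\Rightarrow(2)$, with $L$ and $\pi$ as in the previous proof. Taking direct sums shows that the tuples in (2) form a closed convex cone. It is therefore enough to treat $h=\gamma_s$ for $s$ in a dense subset of $\Sigma$, and we assume that $s_1>\dots>s_g$ are rational.

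For $m$ a large factorial, let $\E_m$ be the bundle given by Theorem \ref{es}(2) for $z=m^2s$. Consider the vector bundle $\G_m={m_A}_*\pi^*\E_m$. Fix a rational number $t$ different from all $s_j$, and let $i_0=i(s,t)$.

The bundle $B=\pi_*\OO_A$ has a finite left resolution by direct sums of line bundles $\OO(k)$. Dualizing such a resolution of $B^\vee$, we also get a finite right resolution of this kind. For the finitely many $k$ which occur, and for large $m$, the bundle $\E_m(m^2t+k)$ has cohomology only in degree $i_0$. Hence $H^i(\E_m(m^2t)\otimes B)$ vanishes for $i>i_0$ by the first resolution, and for $i<i_0$ by the second. Moreover
$$\chi(\E_m(m^2t)\otimes B)=c_m\Bigl(\prod_j(t-s_j)+o(1)\Bigr),\qquad c_m=\frac{m^{2g}\rk\E_m\cdot\rk B}{g!}.$$
By semicontinuity $\pi^*\E_m\otimes L^{m^2t}\otimes\beta$ has the same cohomology dimensions for general $\beta$. By Lemma \ref{rescale}(b), $c_m^{-1}h_{\G_m}(t)$ then tends to $\prod_j(1+|s_j|)\cdot\gamma_s(t)$. Theorem \ref{index} and Lemma \ref{compact}(c) show that the convergence is locally uniform along a subsequence.
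\end{proof}

\noindent
{\bf First consequences.}
For $\F\ne0$ and $\mu$ as in Theorem \ref{index}, put
$$\lambda(\F)=\max\{s_1\mid s\in\Supp\mu\}.$$
By Lemma \ref{compact}(a), this is the infimum of the numbers $\tau$ such that $h^i_\F(t)=0$ for all $i>0$ and $t>\tau$. So it depends only on $\F$. By Corollary \ref{criterion}, $\F$ is $GV$ if and only if $\lambda(\F)\le0$, and it satisfies $IT_0$ if and only if $\lambda(\F)<0$. Serre vanishing gives $\lambda(\F)<\infty$.

\begin{corollary}\label{positive}
(a) For every real $\tau\ge\lambda(\F)$, the expansion of $\chi_\F(t)$ in powers of $t-\tau$ has nonnegative coefficients.

\noindent (b) The function $h^0_\F$ is nondecreasing and convex. On each compact interval, every $h^i_\F$ becomes convex after adding a suitable multiple of $t^2$. In particular $h^i_\F$ has one-sided derivatives everywhere, is differentiable outside a countable set, and its derivative can only jump upwards.
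\end{corollary}

\begin{proof}
(a) For $t>\tau$ we have $\chi_\F(t)=\gamma^0_\mu(t)$. For $s\in\Supp\mu$, the function $\gamma^0_s$ is in this range a positive multiple of a product of factors $(t-\tau)+(\tau-s_j)$, with $\tau-s_j\ge0$.

\noindent (b) Each $\gamma^0_s$ is nondecreasing and convex. Each nonzero $\gamma^i_s$ is zero outside an interval. On that interval it is a nonnegative polynomial vanishing at the finite endpoints, so its derivative can only jump upwards there. The coefficients of this polynomial are bounded independently of $s$. Hence on a given compact interval there is a single constant $c$ making all the $\gamma^i_s+ct^2$ convex. Now integrate.
\end{proof}

\begin{question}
The decomposition in Theorem \ref{es}(1) is unique. Is the same true of the measure in Theorem \ref{index}? We do not know, and uniqueness is not used below.
\end{question}

\section{Tensor products of $M$-regular sheaves}

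The morphism $\pi$ can also be used to move examples from projective space to $A$. The ideal below is due to Caviglia \cite{caviglia}; we check the one property that we need.

\begin{theorem}\label{tensor}
On every abelian variety of dimension $g\ge5$ there are coherent sheaves $\F$ and $\G$, both satisfying $IT_0$, such that $\F\otimes\G$ is not a $GV$-sheaf.
\end{theorem}

\begin{proof}
Choose $k>0$ with $k^2-g+1>3k+2$. Let $R=\CC[x,y,z,w]$, $f=xz^{k-1}-yw^{k-1}$ and $M=R/(x^k,y^k,f)$. Graded by the degree in $x,y$, the ring $R/(f)$ is the Rees algebra of the ideal $\mathfrak a=(z^{k-1},w^{k-1})\subset\CC[z,w]$. For $j\ge k$, the part of $M$ of degree $j$ in $x,y$ is therefore
$$\mathfrak a^j/(z^{k(k-1)},w^{k(k-1)})\,\mathfrak a^{j-k}.$$
This has finite length, and it is zero for $j\ge2k-1$. So these parts form a submodule of $M$ of finite length. For $j=k$ the class of $(zw)^{k(k-1)-1}$ is nonzero, and its total degree in $M$ is $k+k(k-1)-2=k^2-2$. Thus the local cohomology $H^0_{\mathfrak m}(M)$ is nonzero in degree $k^2-2$.

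Add $g-3$ further variables, and consider in $\PP^g$ the subschemes $Y=(x^k=y^k=0)$, $D=(f=0)$ and $Z=Y\cap D$. By the K\"unneth formula, the polynomial extension of $M$ has nonzero $H^{g-3}_{\mathfrak m}$ in degree $k^2-2-(g-3)$. Since $g-3\ge2$, this means that
\begin{equation}\label{nonzero}
H^{g-4}(\PP^g,\OO_Z(k^2-g+1))\ne0.
\end{equation}

Let $\pi:A\to\PP^g$ be finite, hence flat, with $\pi^*\OO(1)=L$. Put $\F=\pi^*\OO_Y(2k+1)$ and $\G=\pi^*\OO_D(k+1)$. Both have Koszul resolutions by sums of positive powers of $L$, so both satisfy $IT_0$. Suppose that $\F\otimes\G=\pi^*\OO_Z(3k+2)$ is $GV$. Then $\pi^*\OO_Z(k^2-g+1)$ satisfies $IT_0$ by Proposition \ref{twist}. This contradicts (\ref{nonzero}), because $\OO_{\PP^g}$ is a direct summand of $\pi_*\OO_A$.
\end{proof}

\section{Subschemes of minimal degree}

Let $X\subset A$ be a closed subscheme of dimension $d$, with $1\le d\le g-1$, and let $\deg X=(L^d\cdot X)$. Its \emph{initial degree} and its \emph{regularity} are
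$$\iota(X)=\sup\{t\mid h^0_{\I_X}(t)=0\}\qquad\hbox{and}\qquad\lambda(X)=\lambda(\I_X).$$
Both are nonnegative, since for $t<0$ we have $h^0_{\I_X}(t)=0$ and $h^g_{\I_X}(t)\ge h^g_{\OO_A}(t)>0$.

\begin{definition}
$X$ is \emph{arithmetically Cohen--Macaulay} (ACM) with respect to $L$ if $h^i_{\I_X}\equiv0$ for $1\le i\le d$.
\end{definition}

For instance, $X$ is ACM if $\OO_X$ has a resolution of length $g-d$, starting with $\OO_A$, by sums of line bundles whose classes are multiples of $c_1(L)$. Further examples appear in \S6. The next statement is an analogue of the multiplicity bounds conjectured by Huneke and Srinivasan for graded Cohen--Macaulay algebras and proved in \cite{es1}.

\begin{theorem}\label{degree}
If $X$ is ACM, then
$$\iota(X)^{g-d}\ \le\ \frac{(g-d)!}{g!\,\chi(L)}\,\deg X\ \le\ \lambda(X)^{g-d}.$$
The second inequality holds for every $X$. If the first is an equality, then $\lambda(X)=\iota(X)$.
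\end{theorem}

\begin{proof}
Write $\lambda=\lambda(X)$ and $\iota=\iota(X)$. The coefficient of $(t-\lambda)^d$ in $\chi_{\I_X}(t)=\chi(L)t^g-\chi_{\OO_X}(t)$ is $\chi(L)\binom gd\lambda^{g-d}-\deg X/d!$. So the second inequality follows from Corollary \ref{positive}(a).

Assume that $X$ is ACM. The ideal sequence gives
$$h^i_{\OO_X}\equiv0\ \hbox{ for }0<i<d,\qquad h^0_{\OO_X}=h^0_{\OO_A}-h^0_{\I_X}.$$
Let $\mu$ be a measure for $\OO_X$ as in Theorem \ref{index}. By Lemma \ref{compact}(a), every $s\in\Supp\mu$ has $s_1=\dots=s_d$ and $s_{d+1}=-\infty$. Also $s_1\ge0$, since $h^0_{\OO_X}(t)=0$ for $t<0$. Hence there is a compactly supported measure $\nu$ on $[0,\infty)$ with
\begin{equation}\label{acm}
h^0_{\OO_X}(t)=\int_{x<t}(t-x)^d\,d\nu(x),\qquad h^d_{\OO_X}(t)=\int_{x>t}(x-t)^d\,d\nu(x).
\end{equation}
Letting $t\to\infty$, we see that $\nu$ has total mass $\deg X/d!$.

Since $h^0_{\I_X}$ is nondecreasing, $h^0_{\OO_X}(t)=\chi(L)t^g$ for $0\le t\le\iota$. Differentiating (\ref{acm}) $d$ times gives
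$$\nu([0,\iota))=\chi(L)\binom gd\iota^{g-d}.$$
This proves the first inequality. If equality holds, then $\nu([\iota,\infty))=0$, so $h^d_{\OO_X}(t)=0$ for $t>\iota$. For such $t$ it follows that $h^i_{\I_X}(t)=0$ for all $i>0$. Thus $\lambda\le\iota$, and the reverse inequality has just been proved.
\end{proof}

For principal polarizations we obtain a new characterization of the $GV$-subschemes of \cite{pp2}. Here $L=\OO_A(\Theta)$.

\begin{theorem}\label{minimal}
Let $(A,\Theta)$ be an indecomposable principally polarized abelian variety. Every ACM subscheme of dimension $d$ has degree at least $g!/(g-d)!$, the degree of the minimal class. For any $X$ of dimension $d$ the following are equivalent:

\noindent (a) $X$ is ACM and $\deg X=g!/(g-d)!$.

\noindent (b) $\I_X(\Theta)$ is a $GV$-sheaf.
\end{theorem}

\begin{proof}
A general translate of $\Theta$ does not contain $X$, so $h^0_{\I_X}(1)=0$ and $\iota(X)\ge1$. Theorem \ref{degree} gives the lower bound. Under (a) it also gives $\lambda(X)=\iota(X)=1$, which implies (b).

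Assume (b), and put $\F=\I_X(\Theta)$. Then $\I_X(2\Theta)$ satisfies $IT_0$. By a theorem of Meng and Popa (\cite{mp}, Theorem A; see also \cite{hj}), this forces $X$ to be integral and nondegenerate. For such $X$, the translates of $\Theta$ containing it form a family of dimension at most $g-d-1$ (\cite{pp2}, Lemma 4.4). In other words $\codim V^0(\F)\ge d+1$.

Up to the involution of $\widehat A$, the sheaf $\G=R^g\widehat\SS(\R\Delta\F)$ is supported on $V^0(\F)$, and $R^i\widehat\SS\F\cong\mathcal{E}xt^i(\G,\OO_{\widehat A})$ (\cite{pp3} \S2). Hence $R^i\widehat\SS\F=0$ for $i\le d$. For $k<0$, Mukai's inversion theorem gives $V_{k,n}(\alpha)=\R\SS(V')$ with $V'$ a vector bundle. Therefore
$$H^i(A,\F\otimes V_{k,n}(\alpha))\cong H^i(\widehat A,\R\widehat\SS\F\otimes V')=0\qquad\hbox{for }i\le d.$$
So for $1\le i\le d$ the function $h^i_{\I_X}$ vanishes when $t<1$. It vanishes when $t>1$ by (b), and thus $X$ is ACM. Finally $\lambda(X)\le1\le\iota(X)$, so Theorem \ref{degree} gives the degree.
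\end{proof}

\begin{remark}
The $GV$-subschemes have been classified for $d=1$ and $d=g-2$ in \cite{pp2}, and for $d=2$ and $d=g-3$ in \cite{cmps} and \cite{chen}. In these dimensions, and in codimension at least $2$, an ACM subscheme of minimal degree is therefore a $W_d$ in a Jacobian or the Fano surface of a cubic threefold, up to sign and translation. In general, Theorem \ref{minimal} makes the conjecture that minimal class implies generic vanishing equivalent to the assertion that subvarieties of minimal class are ACM.
\end{remark}

\section{Regularity of Brill--Noether loci}

\subsection{Statements.}

Let $C$ be a smooth projective curve of genus $g\ge2$, with Jacobian $(J,\Theta)$. We take $L=\OO_J(\Theta)$, with class $\theta$. Fix $r\ge0$ and $d\le g-1$; residuation reduces the general case to this one. Put
$$a=r+1,\qquad b=g-d+r,\qquad\rho=g-ab,$$
so that $a\le b$. \emph{Throughout this section we assume that $\rho\ge0$ and that the scheme $W=W^r_d(C)$ has dimension $\rho$.} This holds for a general curve. We view $W$ inside $J$ by means of a point of $C$.

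For $x\in[0,1]^a$ write $|x|=x_1+\dots+x_a$, and define a measure on this cube by
$$d\sigma=\frac{1}{a!\,\prod_{i=0}^{a-1}i!\,(b-a+i)!}\ \prod_{i<j}(x_i-x_j)^2\prod_ix_i^{b-a}\ dx.$$

\begin{theorem}\label{bn}
We have $h^i_{\I_W}\equiv0$ for $1\le i\le\rho$; in particular $W$ is ACM when $\rho>0$. For $t\ge0$ the only nonzero rank functions of $\I_W$ are
$$h^0_{\I_W}(t)=t^g-\frac{g!}{\rho!}\int_{|x|<t}(t-|x|)^\rho\,d\sigma,\qquad h^{\rho+1}_{\I_W}(t)=\frac{g!}{\rho!}\int_{|x|>t}(|x|-t)^\rho\,d\sigma.$$
\end{theorem}

\begin{theorem}\label{bn-reg}
(1) $\I_W(k\Theta)$ is $GV$ if and only if $k\ge r+1$. It satisfies $IT_0$ if and only if $k\ge r+2$.

\noindent (2) For all $i>0$ we have $\codim V^i\bigl(\I_W((r+1)\Theta)\bigr)\ge i+r(r+2)$.

\noindent (3) If $r\ge1$, then $\I_W(k\Theta)$ is $M$-regular if and only if $k\ge r+1$.
\end{theorem}

By the generation results of \cite{pp1} (see also \cite{pp3} \S5), part (3) implies:

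\begin{corollary}
For $r\ge1$ the sheaf $\I_W((r+1)\Theta)$ is continuously globally generated, and the scheme $W$ is cut out by divisors in $|(r+2)\Theta|$.
\end{corollary}

For $r=0$, Pareschi and Popa bound the regularity by combining the Eagon--Northcott complex with a vanishing theorem for Picard bundles (\cite{pp3} \S7.2). We follow their idea, using the Lascoux complex instead. The new point is that this complex separates into $r+2$ strands, and the cohomology of the $s$-th strand changes degree exactly at the twist $t=s$.

\subsection{Picard bundles and the Lascoux complex.}

We recall the determinantal structure of $W$ (\cite{acgh} Ch.~IV \S3, Ch.~VII \S2 and Ch.~VIII \S2). Let $m\gg0$, and let $\mathcal P$ be a Poincar\'e bundle on $C\times J$, normalized at the chosen point $p_0$. Let $D$ be a reduced divisor of degree $m$ on $C$, and $N=\OO_C(dp_0+D)$. The Picard bundle $E={p_J}_*(p_C^*N\otimes\mathcal P)$ has rank $\ell=m-(b-a)$, and $\ch(E)=\ell-\theta$. Evaluation along $D$ gives a map $E\to F$, where $F$ is a direct sum of $m$ line bundles in ${\rm Pic}^0(J)$. The scheme $W$ is the locus where this map has rank at most $\ell-a$.

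Write $T^{p,q}=E^{\otimes p}\otimes(E^\vee)^{\otimes q}$.

\begin{lemma}\label{picard}
(a) Fix $p,q,n$ and $k\ne0$. If $m$ is large enough, then for every $\alpha$ the bundle $T^{p,q}\otimes V_{k,n}(\alpha)$ has cohomology only in degree $0$ when $k>0$, and only in degree $g$ when $k<0$.

\noindent (b) $\dim V^i(T^{p,0})\le p$ for all $i$.
\end{lemma}

\begin{proof}
Let $v:C\to\widehat J$ be the map defined by $\mathcal P$. On $C^{p+q}$ consider
$$u(x,y)=\sum_{i=1}^pv(x_i)-\sum_{j=1}^qv(y_j)\in\widehat J,\qquad\N=N^{\boxtimes p}\boxtimes(\omega_C\otimes N^{-1})^{\boxtimes q}.$$
Relative duality gives $E^\vee=\R{p_J}_*(p_C^*(\omega_C\otimes N^{-1})\otimes\mathcal P^{-1})[1]$. By the K\"unneth and projection formulas, for any vector bundle $V$ on $J$,
\begin{equation}\label{exchange}
H^i(J,T^{p,q}\otimes V)\cong H^{i+q}(C^{p+q},\N\otimes\mathbf Lu^*\R\widehat\SS V).
\end{equation}
For $V=\xi\in{\rm Pic}^0(J)$, the right side vanishes unless $\xi^{-1}$ lies in the image of $u$. This proves (b).

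For $V=V_{k,n}(\alpha)$, the transform $\R\widehat\SS V$ is a vector bundle placed in degree $0$ if $k>0$, and in degree $g$ if $k<0$. So for (a) it suffices to show that, for a fixed bundle $U$ on $C^{p+q}$ and $m\gg0$, the bundle $\N\otimes U$ has cohomology only in degree $q$. If $U$ is a box product of line bundles, this follows from the K\"unneth formula. In general, take left resolutions of $U$ and $U^\vee$ by sums of such box products, truncated after $p+q+1$ steps, and dualize the second. The first gives the vanishing above degree $q$, and the second gives it below. Choosing the resolutions on $C^{p+q}\times\widehat J$, for the whole family, makes the bound on $m$ independent of $\alpha$.
\end{proof}

Since $W$ has the expected codimension $ab$, the Lascoux complex
$$0\to K_{ab}\to\dots\to K_1\to K_0=\OO_J$$
resolves $\OO_W$. (See \cite{lascoux} and \cite{weyman} \S6.1; exactness is inherited from the generic case because determinantal ideals are perfect.) Its terms are $K_i=\bigoplus_{s=0}^aK_{i,s}$, where
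$$K_{i,s}=\bigoplus_{\eta,\beta}S_{(s+\eta_1,\dots,s+\eta_s,\,s^{\ell-a},\,\beta)}E\ \otimes\ S_{(s+\beta'_1,\dots,s+\beta'_s,\,s^{\ell-a},\,\eta')}F^\vee.$$
Here $\eta$ is a partition with at most $s$ parts, each at most $b-s$, and $\beta$ is a partition with at most $a-s$ parts, each at most $s$. They are subject to $s^2+|\eta|+|\beta|=i$, and primes denote conjugate partitions. We call the terms $K_{\bullet,s}$ the \emph{$s$-th strand}.

The first Schur functor above is the product of $(\det E)^s$ with the functor of highest weight
\begin{equation}\label{weight}
(\eta_1,\dots,\eta_s,\,0^{\ell-a},\,\beta_1-s,\dots,\beta_{a-s}-s).
\end{equation}
The latter is a direct summand of $T^{p,q}$, with $p=|\eta|$ and $q=s(a-s)-|\beta|$. Thus:

\noindent $(*)$ \emph{$K_{i,s}$ is a direct summand of a finite sum of bundles $T^{p,q}(-s\Theta)\otimes\xi$, with $\xi\in{\rm Pic}^0(J)$ and $p+q\le s(a+b-2s)\le ab$. If $s=a$, then $q=0$ and $p=i-a^2$.}

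\subsection{The Chern characters of the strands.}

Consider the entire function
$$G(y)=y^{ab}\int_{[0,1]^a}e^{-y|x|}\,d\sigma.$$
Put $c=b-a$. Rescaling the variables and applying the Cauchy--Binet formula for integrals, we get
\begin{equation}\label{hankel}
G(y)=\det\left(\int_0^y\frac{x^{c+i+j}e^{-x}}{(c+i)!\,j!}\,dx\right)_{0\le i,j<a}.
\end{equation}
Each entry is a constant plus a polynomial multiple of $e^{-y}$. Hence
$$G(y)=\sum_{s=0}^aQ_s(y)\,e^{-sy}$$
for unique polynomials $Q_s$, which depend only on $a$ and $b$.

\begin{proposition}\label{strands}
We have $\deg Q_s\le ab$. For $m\gg0$ and every $s$,
$$\sum_i(-1)^i\ch(K_{i,s})=Q_s(\theta)\,e^{-s\theta}.$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Regard $E$, $F$ and the $K_{i,s}$ as representations of $GL_\ell\times GL_m$. We define a homomorphism $\kappa$ from the representation ring to $\QQ[y]/(y^{\ell+1})$. Evaluate a character at the eigenvalues $u_1=e^{\epsilon_1},\dots,u_\ell=e^{\epsilon_\ell}$ on $E$ and at the identity on $F$. Expand the result in the power sums $p_j=\sum_i\epsilon_i^j$. Then substitute $p_1=-y$, and $p_j=0$ for $j\ge2$. This is well defined, because the power sums satisfy no relation in degrees at most $\ell$. For $\ell\ge g$, setting $y=\theta$ gives the Chern character of the associated bundle on $J$.

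We have $\kappa(\det E)=e^{-y}$, and $\kappa(\sum_iu_i^k)=\ell-ky$ for all $k\in\ZZ$. The character with highest weight (\ref{weight}) is a polynomial of degree at most $p+q$ in the sums $\sum_iu_i^k$. Indeed, this holds for the product of a Schur functor of degree $p$ in $E$ and one of degree $q$ in $E^\vee$. The other constituents of that product have smaller $p$ and $q$, so induction applies. It follows that
$$\sum_i(-1)^i\kappa(K_{i,s})=P_s(y)\,e^{-sy},\qquad\deg P_s\le ab,$$
where a priori $P_s$ depends on $m$.

\noindent \emph{Step 2.} We show that $\sum_i(-1)^i\kappa(K_i)\equiv G(y)$ modulo $y^{\ell+1}$. The Lascoux complex arises from the Koszul complex $\bigwedge^\bullet(R\otimes F^\vee)$ by pushing forward from the Grassmannian of $a$-dimensional subspaces $R\subset E$. By the localization formula on this Grassmannian, the character of $\sum_i(-1)^iK_i$ is
$$\sum_{|I|=a}\ \frac{\prod_{i\in I}(1-u_i)^m}{\prod_{i\in I,\,j\notin I}(1-u_i/u_j)}.$$
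By the Cauchy--Binet and Vandermonde formulas this equals $\det(c_{i-j})_{0\le i,j<a}$, where for small $\epsilon$
$$c_k=\sum_{i=1}^\ell\frac{u_i^k(1-u_i)^m}{\prod_{j\ne i}(1-u_i/u_j)}=-\frac1{2\pi\sqrt{-1}}\oint_{|u-1|=1/2}\frac{u^{k-1}(1-u)^m}{\prod_j(1-u/u_j)}\,du.$$

Put $v=u/(1-u)$. Then
$$\prod_j(1-u/u_j)=(1-u)^\ell\prod_j\bigl(1+v(1-e^{-\epsilon_j})\bigr).$$
The logarithm of the last product is $vp_1$ plus a series linear in the $p_j$ with $j\ge2$. So our substitution turns this product into $e^{-yv}$. Recall that $m-\ell=c$. Changing variables from $u$ to $v$, we obtain
$$\kappa(c_{i-j})=\frac1{2\pi\sqrt{-1}}\oint\Bigl(1-\frac1{1+v}\Bigr)^i\Bigl(1+\frac1v\Bigr)^j\frac{e^{yv}\,dv}{v(1+v)^{c+1}},$$
over a large positively oriented circle.

Row and column operations replace the first two factors by $(-1)^i(1+v)^{-i}$ and $v^{-j}$, without changing the determinant. By the convolution rule for the Laplace transform, the $(i,j)$ entry becomes
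$$(-1)^i\int_0^y\frac{x^{c+i}e^{-x}}{(c+i)!}\cdot\frac{(y-x)^j}{j!}\,dx.$$
Further column operations replace $(y-x)^j$ by $(-x)^j$. The signs cancel, and we arrive at (\ref{hankel}).

\noindent \emph{Step 3.} By Steps 1 and 2, the function $\sum_s(P_s-Q_s)e^{-sy}$ vanishes to order greater than $\ell$ at $0$. It satisfies a linear differential equation with constant coefficients whose order is independent of $m$. So it is identically zero for $m\gg0$, and then $P_s=Q_s$ for all $s$.
\end{proof}

\subsection{Proofs of the theorems.}

\begin{proof}(\emph{of Theorem \ref{bn}}.)
By continuity we may assume that $t=k/n^2$ is rational and not an integer. Put $V=V_{k,n}(\alpha)$, and take $m\gg0$. For $\xi\in{\rm Pic}^0(J)$, the bundle $V(-s\Theta)\otimes\xi$ has the form $V_{k-sn^2,n}(\alpha')$. By $(*)$ and Lemma \ref{picard}(a), the bundle $K_{i,s}\otimes V$ has cohomology only in degree $0$ if $s<t$, and only in degree $g$ if $s>t$.

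Hence the spectral sequence
$$E_1^{1-i,j}=H^j(K_i\otimes V)\Rightarrow H^{1-i+j}(\I_W\otimes V),\qquad1\le i\le ab,$$
has only the rows $j=0$ and $j=g$. No differential connects them, since $ab\le g$. The first row lies in total degrees at most $0$, and the second in total degrees at least $g+1-ab=\rho+1$. So $h^i_{\I_W}(t)=0$ for $1\le i\le\rho$. As $\I_W\otimes V$ has no cohomology in negative degrees, $h^0(\I_W\otimes V)$ is the Euler characteristic of the first row.

Now let $t>0$. The strand $s=0$ is just $\OO_J$, so Proposition \ref{strands} and Riemann--Roch give
$$h^0_{\I_W}(t)=t^g-f(t),\qquad f(t)=\sum_{0\le s\le a,\ s<t}\ \int_JQ_s(\theta)\,e^{(t-s)\theta}.$$
This formula defines $f$ for all real $t>0$, and we compute its Laplace transform. For $j\le g$ and $y>0$,
$$\int_s^\infty\Bigl(\int_J\theta^je^{(t-s)\theta}\Bigr)e^{-yt}\,dt=\frac{g!}{(g-j)!}\int_s^\infty(t-s)^{g-j}e^{-yt}\,dt=g!\,y^{j-g-1}e^{-sy}.$$
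Since $\deg Q_s\le ab\le g$, we get
$$\int_0^\infty f(t)e^{-yt}\,dt=g!\,y^{-g-1}G(y)=g!\,y^{-\rho-1}\int e^{-y|x|}\,d\sigma.$$
This is also the Laplace transform of $\frac{g!}{\rho!}\int_{|x|<t}(t-|x|)^\rho\,d\sigma$. The two functions are continuous away from the integers, so they agree there. This proves the formula for $h^0_{\I_W}$.

For $t>a$ all the strands contribute to $f$, so $f(t)=\chi_{\OO_W}(t)$. We deduce the identity of polynomials
\begin{equation}\label{hilbert}
\chi_{\OO_W}(t)=\frac{g!}{\rho!}\int(t-|x|)^\rho\,d\sigma.
\end{equation}
Finally, for $t>0$ the ideal sequence gives $h^i_{\I_W}(t)=0$ when $i>\rho+1$. So $h^{\rho+1}_{\I_W}$ is determined by $h^0_{\I_W}$ and (\ref{hilbert}), and it has the stated value.
\end{proof}

\begin{proof}(\emph{of Theorem \ref{bn-reg}}.)
We begin with (2). Take $m\gg0$, and suppose that $H^i(\I_W(a\Theta)\otimes\xi)\ne0$ with $i>0$. Then $H^{i+j-1}(K_{j,s}(a\Theta)\otimes\xi)\ne0$ for some $j\ge1$ and some $s$. In particular $i+j-1\le g$. By $(*)$ and Lemma \ref{picard}(a), with $n=1$, we must have $s=a$. By $(*)$ and Lemma \ref{picard}(b), the point $\xi$ then lies in one of finitely many closed sets of dimension at most
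$$j-a^2\le g-i-(a^2-1).$$
Since $a^2-1=r(r+2)$, this proves (2).

Thus $\I_W(a\Theta)$ is $GV$, and it is $M$-regular if $r\ge1$. By Proposition \ref{twist}, $\I_W(k\Theta)$ satisfies $IT_0$ for $k>a$. On the other hand, Theorem \ref{bn} shows that $h^{\rho+1}_{\I_W}(t)>0$ for $0\le t<a$. By Corollary \ref{criterion}, $\I_W(a\Theta)$ does not satisfy $IT_0$, and $\I_W(k\Theta)$ is not $GV$ for $k<a$. This gives (1) and (3).
\end{proof}

\begin{example}[The singular locus of $\Theta$]
Let $C$ be non-hyperelliptic of genus $g\ge4$, and $W=W^1_{g-1}$. Then $a=b=2$ and $G(y)=1-(2+y^2)e^{-y}+e^{-2y}$. Hence
$$h^0_{\I_W}(t)=g(g-1)(t-1)^{g-2}+2(t-1)^g\qquad\hbox{for }1\le t\le2.$$
In particular $h^0(\I_W(2\Theta)\otimes\alpha)=g^2-g+2$ for general $\alpha$.
\end{example}

\begin{remark}
Summing over the strands gives $\ch(\OO_W)=G(\theta)$, and $G$ is the distribution function of the largest eigenvalue in the Laguerre unitary ensemble. The class of $\OO_W$ and its Euler characteristic were computed in other forms by Anderson--Chen--Tarasca \cite{act} and Chan--Pflueger \cite{cp}. Links between such determinantal classes, growth models and random matrices are also known (\cite{johansson}, \cite{ims}). What is new in Theorem \ref{bn} is the determination of the individual cohomology groups.
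\end{remark}

\end{document}
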